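\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ngo}{\mathfrak{n}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\sg}{\mathfrak{s}}
\newcommand{\pca}{\mathcal{P}}
\newcommand{\wca}{\mathcal{W}}
\newcommand{\fca}{\mathcal{F}}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\gb}{\overline{\gamma}}
\newcommand{\Bt}{\widetilde{B}}
\newcommand{\unm}{\tfrac12}
\newcommand{\unc}{\tfrac14}
\newcommand{\Gl}{\mathrm{GL}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{sc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
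\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{Ricci flow on nilmanifold bundles and solsolitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the total space of a nilmanifold bundle carries an open set of metrics whose Ricci flow is immortal and converges, on the universal cover and after rescaling, to a canonical expanding soliton. The only hypothesis is that the base has a stable harmonic-Einstein metric for the semisimplified monodromy. The nilpotent Lie algebra and the extension class are arbitrary, the monodromy need not be semisimple, and the metrics need not have any symmetry. Thus the manifold may carry no soliton, and even no locally homogeneous metric. The hypothesis holds for every closed infrasolvmanifold and for every nilmanifold bundle over a compact quotient of an irreducible noncompact symmetric space of higher rank. In these cases the limit is a solsoliton.
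\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Lott \cite{Lt1} proved that a Ricci flow on a closed $3$-manifold with curvature $O(t^{-1})$ and diameter $O(\sqrt t)$ is asymptotic, on the universal cover, to a homogeneous expanding soliton. This led Lauret \cite{L2} to study {\it solsolitons}, the left-invariant metrics on simply connected solvable Lie groups such that
$$
\Ric=cI+D,\qquad c\in\RR,\quad D\ \mbox{a derivation}.
$$
He showed that each one is built from a {\it nilsoliton} (the nilpotent case) and an abelian algebra of symmetric derivations. By work of B\"ohm and Lafuente \cite{BL1,BL4}, solsolitons account for all blow-down limits of immortal {\it homogeneous} Ricci flows. We ask whether, in higher dimensions, they also describe the Ricci flow of metrics without symmetries on closed manifolds. Payne \cite{Py} expressed the hope that homogeneous metrics attract nearby flows.

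The natural candidates are manifolds fibred by nilmanifolds, such as solvmanifolds. However, such a manifold is often not a quotient of any solsoliton. The fibre may admit no nilsoliton, the monodromy may fail to be semisimple, as in the last example of \cite{L2}, or the Euler class may be nonzero. There is then no self-similar solution to perturb, and there may be no locally homogeneous one either.

Our main result, Theorem \ref{main}, says that none of these obstructions matters for the flow. It is enough that the base carry a stable solution of Lott's harmonic-Einstein equations for the {\it semisimplification} of the monodromy. An open set of metrics on the total space then has immortal Ricci flow, with curvature $O(t^{-1})$ and diameter $O(\sqrt t)$, converging on the universal cover to one and the same expanding soliton. The flow replaces the Lie bracket and the monodromy by a canonical degeneration, described in Section \ref{git}. In Section \ref{exa} we verify the hypothesis for:
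\begin{itemize}
\item[(a)] all closed infrasolvmanifolds, where the limit is given by Lauret's construction and depends only on the fundamental group;
\item[(b)] all nilmanifold bundles over compact quotients of an irreducible symmetric space of noncompact type which is not real or complex hyperbolic;
\item[(c)] all nilmanifold bundles with unipotent monodromy over closed negatively curved Einstein manifolds of dimension $\geq3$.
\end{itemize}
For compact quotients of completely solvable groups, the open set contains every left-invariant metric.

The closest earlier results restrict the dimension, the base or the symmetry of the metrics. Lott \cite{Lt2} has treated arbitrary metrics on flat, Nil and Sol $3$-manifolds, and Guzhvina \cite{Gz} proved that almost flat metrics have immortal flows. Flows with local abelian symmetry were studied in \cite{HI,Lt1,Kn,W}. Flows with nilpotent symmetry were studied in \cite{GS}, in \cite{Gi} (zero bundle curvature) and in \cite{Wo}, which includes bundles over a circle. Uniqueness of the limit of homogeneous flows on completely solvable groups is due to \cite{BL2}. The stability results in \cite{GIK,WW} concern decaying perturbations of a simply connected soliton.

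Our main tool is a monotone functional for invariant metrics (Section \ref{ent}). It combines the expander entropy of \cite{FIN}, in the reduced form given by Lott \cite{Lt1} for abelian fibres, with the $\beta$-volume of \cite{BL1}. The sign of its derivative comes from Lauret's estimate in \cite{L1,L2}. We show that its local supremum is approached on the given manifold, although it need not be attained there, and that the flow cannot escape from the almost maximizing metrics. Collapse destroys the non-invariant part of the metric (Section \ref{conv}).

The result concerns an open set of initial metrics, not all of them. It does not cover bases with moduli, such as a hyperbolic surface with trivial monodromy.

\section{Nilpotent fibrations and harmonic-Einstein metrics}\label{fib}

Let $M=\Gamma\backslash X$ be a closed manifold with universal cover $X$.

\begin{definition}
A {\it nilpotent fibration} of $M$ is a free and proper action on $X$ of a simply connected nilpotent Lie group $N$, normalized by $\Gamma$, such that $\Lambda=\Gamma\cap N$ is a lattice in $N$ and a finite index subgroup of $\Gb=\Gamma/\Lambda$ acts freely on $\Bt=X/N$.
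\end{definition}

Every bundle with fibre $\Lambda\backslash N$ and affine structure group over a closed aspherical manifold is of this form. The base $B=\Gb\backslash\Bt$ is the quotient of a closed manifold by a finite group. Functions, tensors, bundles and diffeomorphisms on $B$ mean $\Gb$-equivariant ones on $\Bt$.

The group $\Gamma$ acts by conjugation on the Lie algebra $\ngo$ of $N$, with integral characteristic polynomials and determinants $\pm1$. The semisimplification of this action is a representation $\rho_0$ of $\Gb$. Let $\pca$ be the symmetric space of inner products on its underlying vector space, with metric $g_\pca=\unc\tr(u^{-1}du)^2$.

We recall from \cite{C1} that a representation of $\Gb$ has an equivariant harmonic map $\Bt\to\pca$ if and only if it is semisimple. Such a map minimizes energy, and two of them are joined by a one-parameter group of transvections commuting with the representation. Hence every metric $\gamma$ on $B$ determines a tensor $\Theta_\gamma=u^*g_\pca$, where $u$ is harmonic and $\rho_0$-equivariant. Following \cite{Lt1}, we call $\gamma$ {\it harmonic-Einstein} if
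\begin{equation}\label{HE}
\Ric(\gamma)-\Theta_\gamma=-\unm\gamma.
\end{equation}
Consider the functional
\begin{equation}\label{nu}
\nu(\gamma)=\inf_f\,\sup_u\int_B\big(\scal(\gamma)+|\nabla f|^2-f-|du|^2\big)\,dm,\qquad dm=e^{-f}d\vol_\gamma.
\end{equation}
Here $u$ runs over $\rho_0$-equivariant maps, and $f$ is always normalized by $\int_Bdm=1$. If $\gamma$ satisfies (\ref{HE}) and $u$ is harmonic, then $\scal(\gamma)-|du|^2=-\unm\dim B$. By Jensen's inequality the infimum is then attained at a constant $f$, and
\begin{equation}\label{nuval}
\nu(\gamma)=-\unm\dim B-\log\vol(\gamma).
\end{equation}
Given a metric $\gb$, we put $\dist(\gamma)=\inf_\varphi\|\varphi^*\gamma-\gb\|_{C^3(\gb)}$, where $\varphi$ runs over the diffeomorphisms of $B$.

\begin{definition}\label{stable}
A harmonic-Einstein metric $\gb$ is {\it stable} if there is $\varepsilon>0$ such that whenever $\dist(\gamma)\leq2\varepsilon$:
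\begin{itemize}
\item[(i)] $\nu(\gamma)\leq\nu(\gb)$;
\item[(ii)] if $\gamma$ is harmonic-Einstein, then it is a pull-back of $\gb$.
\end{itemize}
\end{definition}

This condition involves only $B$ and $\rho_0$. The following is the main result of the paper.

\begin{theorem}\label{main}
Let $M$ be a closed manifold with a nilpotent fibration whose base has a stable harmonic-Einstein metric $\gb$. Then there are a complete expanding Ricci soliton $(X_\infty,g_\infty)$ and a nonempty open set of smooth metrics on $M$ such that every Ricci flow $g(t)$ starting in this set has the following properties.
\begin{itemize}
\item[(i)] It exists for all $t\geq0$, with $|\Rm|=O(t^{-1})$ and $\diam=O(\sqrt t)$.
\item[(ii)] $(M,t^{-1}g(t))$ converges to $(B,\gb)$ in the Gromov--Hausdorff sense.
\item[(iii)] For any $t_i\to\infty$ and $x_i\in X$, a subsequence of $(X,t_i^{-1}g(t_i),x_i)$ converges smoothly, in the pointed Cheeger--Gromov sense, to $(X_\infty,g_\infty)$.
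\end{itemize}
The soliton is given by {\rm(\ref{ginf})}. It depends only on $\gb$, on $\ngo$ and on the outer action of $\Gb$ on $\ngo$.
\end{theorem}

\section{Variety of nilpotent Lie algebras with monodromy}\label{git}

Let $\mu$ be the bracket of $\ngo$. Linear maps act on brackets by $h.\mu=h\mu(h^{-1}\cdot,h^{-1}\cdot)$, and norms of tensors are sums over all ordered indices. If $\mu\ne0$, it lies in a stratum $\mathcal S_\beta$ of the variety of nilpotent Lie algebras. We state the facts we need in terms of the eigenvalues of $(\beta+\|\beta\|^2I)/(2\|\beta\|^2)$, which we call {\it weights}.

\begin{theorem}[\cite{L1,LW,BL3}]\label{strata}
If $\ngo$ is not abelian, it has a decreasing filtration $\ngo_{\geq\lambda}$, preserved by $\Aut(\ngo)$, with positive rational weights and with $[\ngo_{\geq\lambda},\ngo_{\geq\lambda'}]\subset\ngo_{\geq\lambda+\lambda'}$. Let $V=\bigoplus V_\lambda$ be the associated graded space, let $\mu_0$ be the induced bracket, and put $D|_{V_\lambda}=\lambda I$. Then
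\begin{equation}\label{trD}
\tr D(D-\unm I)=0,
\end{equation}
and $0\notin\overline{H.\mu_0}$, where $H$ is the kernel of
$$
\chi:\textstyle\prod\Gl(V_\lambda)\longrightarrow\RR,\qquad \chi(h)=\sum(2\lambda-1)\log|\det h_\lambda|.
$$
\end{theorem}

For abelian $\ngo$ we use the single weight $\unm$, so that $\chi=0$ and $H=\Gl(V)$. The least weight is denoted by $\lambda_1$.

An inner product on $V$ is {\it graded} if the $V_\lambda$ are orthogonal. Fix one, write any other as $u=|h\cdot|^2$ with $h\in\prod\Gl(V_\lambda)$, and put $\omega(u)=\chi(h)+c_0$. The constant $c_0$ is chosen below. An inner product $u$ on $\ngo$ identifies $V_\lambda$ with the orthogonal complement of $\ngo_{>\lambda}$ in $\ngo_{\geq\lambda}$. This defines $\omega(u)$, makes $D$ a symmetric operator on $\ngo$, and gives an orthogonal decomposition $\mu=\mu_0+\mu_+$, where $\mu_+$ strictly raises weights. Define
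$$
P(u)=\unc|\mu|_u^2-\omega(u).
$$
The scalar curvature of $(N,u)$ is $-\unc|\mu|^2_u$, so for a variation $\dot u=u(v\cdot,\cdot)$ we have
\begin{equation}\label{dP}
\dot P=\tr\big((\Ric_u+\unm I-D)v\big).
\end{equation}

Suppose that $\mu\neq0$. Each $h$ can be written as $e^{s(D-I/2)}h'$ with $h'\in H$, and then $\chi(h)=2s\tr(D-\unm I)^2$ and $h.\mu_0=e^{s/2}h'.\mu_0$. As $|h'.\mu_0|$ is bounded away from zero, there are constants $\kappa>0$ and $C$ such that
\begin{equation}\label{omega}
\omega(u)\leq\kappa\log|\mu_0|_u+C\leq\kappa\log|\mu|_u+C.
\end{equation}
Thus $P$ is bounded below. In all cases we choose $c_0$ so that
$$
\inf P=0.
$$
An automorphism of $\ngo$ preserves $|\mu|_u$ and changes $\omega$ by a constant. Applying (\ref{omega}) to its powers shows that this constant is zero, so $\omega$ and $P$ are $\Aut(\ngo)$-invariant.

Replacing $u$ by $u(e^{-2sD}\cdot,\cdot)$ preserves $|\mu_0|$, and it preserves $\omega$ by (\ref{trD}). It makes $|\mu_+|$ tend to zero as $s\to\infty$. Therefore
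\begin{equation}\label{infgr}
\inf\big\{\unc|\mu_0|_u^2-\omega(u):u\ \mbox{graded}\big\}=0.
\end{equation}

Since the weights are positive, $N$ acts trivially on $V$. We get a representation $\rho:\Gb\to H$ which fixes $\mu_0$ and has semisimplification $\rho_0$. We record $\rho$ by its values on a finite generating set, and let $H$ act on it by conjugation.

\begin{proposition}\label{closed}
The closure of $H.(\mu_0,\rho)$ contains exactly one closed orbit $H.(\mu_\infty,\rho_\infty)$. A pair $(\mu',\rho')$ in the closure lies in this orbit if and only if $H.\mu'$ is closed and $\rho'$ is semisimple.
\end{proposition}

\begin{proof}
The first assertion holds for any real reductive algebraic group \cite{RS}. A real orbit is closed exactly when the complex orbit is closed (see \cite{RS}), so we may argue over $\mathbb C$. Note that $\rho'$ takes values in the stabilizer $H_{\mu'}$.

If $H.\mu'$ is not closed, Kempf's optimal one-parameter subgroup takes $\mu'$ out of its orbit in the limit, and the associated parabolic subgroup contains $H_{\mu'}$ \cite{Ke}. Hence $\rho'$ also has a limit along it, and the orbit of the pair is not closed.

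If $H.\mu'$ is closed, then $H_{\mu'}$ is reductive, and the orbit of the pair is closed if and only if $H_{\mu'}.\rho'$ is closed. By \cite{R}, this means that the image of $\rho'$ has reductive Zariski closure, that is, $\rho'$ is semisimple.
\end{proof}

In particular $\rho_\infty\simeq\rho_0$, as both are semisimple and have the same character. On graded inner products $\omega$ is affine along geodesics, so
$$
P_\infty(u)=\unc|\mu_\infty|^2_u-\omega(u)
$$
is geodesically convex. The norm attains its minimum on $\overline{H.\mu_0}$ on the closed orbit $H.\mu_\infty$. Hence $P_\infty$ attains its minimum, which is $0$ by (\ref{infgr}). The set $\pca_\infty$ of minima is totally geodesic, and it is a single orbit of $H_{\mu_\infty}$ by the uniqueness of minimal vectors \cite{RS}. By (\ref{dP}), it consists of nilsolitons with $\Ric=-\unm I+D$.

Let $N_\infty$ be the simply connected group with Lie algebra $(V,\mu_\infty)$. There is a $\rho_\infty$-equivariant harmonic map $u:(\Bt,\gb)\to\pca_\infty$, because nearest point projection onto $\pca_\infty$ does not increase energy. It is unique up to automorphisms of $\mu_\infty$ commuting with $\rho_\infty$. Viewing $u(y)$ as a left-invariant metric on $\{y\}\times N_\infty$, we define
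\begin{equation}\label{ginf}
X_\infty=\Bt\times N_\infty,\qquad g_\infty=\gb+u.
\end{equation}
Solitons of this form appear in \cite{Lt1} for abelian fibres, and in \cite{LT}.

\section{An entropy for invariant metrics}\label{ent}

A tensor on $M$ is {\it invariant} if its lift to $X$ is $N$-invariant. The Ricci flow preserves invariance, by uniqueness of complete solutions with bounded curvature. The $N$-invariant vertical vector fields are the sections of a bundle $E$ of Lie algebras over $B$, with bracket $\mu$. An invariant metric $g$ consists of a metric $\gamma$ on $B$, a metric on $E$, and a principal connection. Let $F\in\Omega^2(B,E)$ be the curvature of the latter, and write the induced connection on $E$ as
$$
\nabla'=\nabla+\theta,
$$
where $\nabla$ is metric and $\theta$ has symmetric values. Up to sign, $\theta$ is the second fundamental form of the fibres.

The filtration of $\ngo$ gives a $\nabla'$-parallel filtration of $E$, and so an orthogonal splitting $E=\bigoplus E_\lambda$. We extend $D$ by zero on horizontal vectors. Write $\nabla'=\nabla'_0+\nabla'_+$, where $\nabla'_0$ preserves the splitting and the tensor $\nabla'_+$ strictly raises weights. The connection $\nabla'_0$ is flat with holonomy $\rho$. The quantities $\omega$ and $P$ are now functions on $B$, and we put
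$$
\Xi=|F|^2+|\nabla'_+|^2+|\mu_+|^2.
$$

For the Killing fields $U$ defined by $\ngo$, write $\nabla U=T(U)$, and let $T$ vanish on horizontal vectors. By Koszul's formula, the tensor $T$ is linearly equivalent to $(\theta,F,\mu)$. Since $\nabla^2U=\Rm*\,U$, bounds on $T$ and $\Rm,\dots,\nabla^l\Rm$ give a bound on $\nabla^{l+1}T$. Along the Ricci flow, $|\partial_tT|\leq C(|\nabla\Ric|+|\Ric||T|)$. A family of invariant metrics has {\it bounded geometry} if $|T|$ and each $|\nabla^l\Rm|$ are uniformly bounded.

We say that invariant metrics $g_i$ {\it converge} if the data $(\gamma,\nabla,\theta,F,\mu,D)$ converge smoothly, after diffeomorphisms of $B$ and isometries of $E$. If the geometry is bounded and the base metrics converge, then a subsequence converges. Indeed, the curvature of $\nabla'$ is $\ad F$ up to sign, so all these tensors and the curvature of $\nabla$ are bounded with all derivatives. The isomorphism class of the fibre may change in the limit.

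Over a small ball in $\Bt$, trivialize $X$ by radial horizontal lifts and use exponential coordinates on $N$. In these charts the metrics and the transition maps are obtained from the data by solving ODE's. Convergence in the above sense therefore implies pointed Cheeger--Gromov subconvergence of $(X,g_i)$.

We define the entropy of an invariant metric by
\begin{equation}\label{W}
\wca(g)=\inf_f\int_B\big(\scal(\gamma)+|\nabla f|^2-f-|\theta|^2-\unc|F|^2-P\big)\,dm.
\end{equation}
The integral is strictly convex in $e^{-f}$. As in \cite{FIN}, it has a unique minimizer, which depends smoothly on $g$ and solves
\begin{equation}\label{EL}
2\Delta f-|\nabla f|^2-f+\scal(\gamma)-|\theta|^2-\unc|F|^2-P=\wca(g).
\end{equation}
From now on $f$ denotes this minimizer. Note that $d\omega$ is linear in $\theta$. If the geometry is bounded and the base metrics lie in a compact set, the maximum principle and elliptic estimates applied to (\ref{EL}) bound $f$ with all its derivatives.

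Passing to the graded bundle of a Jordan--H\"older filtration of $(E,\nabla'_0)$ only discards off-diagonal blocks of $\theta$. It produces a $\rho_0$-equivariant map $u$ with $|du|^2\leq|\theta|^2$. Since $P\geq0$, we obtain
\begin{equation}\label{Wnu}
\wca(g)\leq\nu(\gamma).
\end{equation}

Let $e^w$ be the volume of the fibres $\Lambda\backslash N.x$, and put
$$
Z=\Ric(g)+\Hess(f+w)+\unm I-D,\qquad J(g)=\int_B(|Z|^2+\Xi)\,dm.
$$
We use the normalized flow
\begin{equation}\label{nrf}
\partial_\tau g=-2\Ric(g)-g,
\end{equation}
which is solved by $(1+t)^{-1}g(t)$, with $\tau=\log(1+t)$, when $g(t)$ is a Ricci flow.

\begin{proposition}\label{mono}
For every invariant variation $h$ we have
\begin{equation}\label{dW}
d\wca_g(h)=-\int_B\langle Z,h\rangle\,dm.
\end{equation}
There is $c=c(\ngo)>0$ such that $\frac{d}{d\tau}\wca\geq cJ$ along invariant solutions of {\rm(\ref{nrf})}.
\end{proposition}

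\begin{proof}
O'Neill's formula \cite[9.37]{B} reads
$$
\scal(g)=\scal(\gamma)-2\Delta w-|\nabla w|^2-|\theta|^2-\unc|F|^2-\unc|\mu|^2.
$$
After integrating by parts, the integral in (\ref{W}) becomes
$$
\int_B\big(\scal(g)+|\nabla(f+w)|^2\big)\,dm+\int_B(\omega-f)\,dm.
$$
The first term is Perelman's $\fca$-functional on $M$, for the probability measure proportional to $e^{-f-w}d\vol_g$. Since $f$ is a minimizer, we may differentiate with $dm$ fixed. The first term then has variation $-\int\langle\Ric+\Hess(f+w),h\rangle\,dm$ by \cite{P}. Moreover $\dot f$ is half the horizontal trace of $h$, and $\dot\omega$ is the vertical trace of $(D-\unm I)h$. This proves (\ref{dW}).

The flow of $\nabla(f+w)$ commutes with $N$ and preserves $\wca$. Thus along (\ref{nrf}) we may take $h=-2(Z+D)$, and
$$
\tfrac{d}{d\tau}\wca=2\int_B|Z|^2\,dm+d\wca_g(-2D).
$$
We compute the last term along the path $g(e^{-2sD}\cdot,\cdot)$. This path preserves $\gamma$, the principal connection, the splitting of $E$ and, by (\ref{trD}), the function $\omega$. We have $|\theta|^2=|\theta_0|^2+\unm|\nabla'_+|^2$, where $\theta_0$ is the symmetric part of $\nabla'_0$. The terms $|\theta_0|^2$ and $|\mu_0|^2$ do not change. Every component of $F$, $\nabla'_+$ or $\mu_+$ raises weights by some $k>0$, and its square norm is multiplied by $e^{-2ks}$. Only finitely many $k$ occur, so $d\wca_g(-2D)\geq c\int\Xi\,dm$.
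\end{proof}

Formula (\ref{dW}) identifies $Z$ with the Euler--Lagrange expression of (\ref{W}). This is a local identity, so it also holds for limits of invariant metrics.

Suppose that such a limit has $\Xi=0$. Then it has the form $\gamma+u$ on $\Bt\times N'$, where $N'$ has a graded bracket $\mu'$ and $u$ is an equivariant map into the graded inner products. Variations of the connection, and off-diagonal variations of $u$, do not change the integrand of (\ref{W}) to first order, because they pair tensors of different weights. With $P'=\unc|\mu'|^2-\omega$, the equation $Z=0$ is therefore equivalent to
\begin{equation}\label{red}
\Ric(\gamma)+\Hess f+\unm\gamma=u^*g_\pca,\qquad 2e^{f}\dv(e^{-f}du)=(\grad P')\circ u.
\end{equation}

\begin{lemma}\label{approx}
The metric $g_\infty$ is an expanding soliton with $\Ric=-\unm I+D$. There are invariant metrics $g_i$ on $M$ which converge to $g_\infty$, whose fibre diameters tend to $0$, and such that $\wca(g_i)\to\nu(\gb)$.
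\end{lemma}

\begin{proof}
The metric $g_\infty$ solves (\ref{red}) with $f$ constant. The function $\log\det u$ is harmonic on $B$, hence constant, and so $\Ric=-\unm I+D$. The Lie derivative of $g_\infty$ along the automorphisms $e^{sD}$ of $N_\infty$ is $2g_\infty(D\cdot,\cdot)$. Thus $g_\infty$ is an expanding soliton.

Choose $h_i\in H$ with $(\mu_i,\rho_i)=h_i.(\mu_0,\rho)\to(\mu_\infty,\rho_\infty)$. Choose a compactly supported smooth function $\psi\geq0$ on $\Bt$ whose $\Gb$-translates sum to $1$. The graded inner products
$$
u_i(y)=\sum_{a\in\Gb}\psi(a^{-1}y)\,\rho_i(a).u(a^{-1}y)
$$
are $\rho_i$-equivariant and converge smoothly to $u$ on compact sets. Pulled back by $h_i$, they are metrics on the graded bundle of $E$.

Fix an invariant principal connection and a splitting of the filtration of $E$. Transfer these metrics to $E$ using the splitting, multiply them by $e^{-2s\lambda}$ in weight $\lambda$, and take $\gb$ as base metric. For fixed $i$ and $s\to\infty$, the tensors $F$, $\nabla'_+$ and $\mu_+$ tend smoothly to zero, and so does the fibre diameter. The remaining data and $\omega$ do not change, up to isometries of $E$. If $s=s_i$ grows fast enough, we get $g_i\to g_\infty$ and $P\to P_\infty\circ u=0$. Hence $\wca(g_i)\to\nu(\gb)$ by (\ref{nuval}).
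\end{proof}

\begin{lemma}\label{limit}
Let $g_i$ be invariant metrics of bounded geometry whose base metrics converge smoothly to $\gamma$. Assume that $\wca(g_i)$ is bounded below and that $J(g_i)\to0$. Then $\gamma$ is harmonic-Einstein. If $\gamma=\gb$, then along a subsequence $g_i\to g_\infty$ and $\wca(g_i)\to\nu(\gb)$.
\end{lemma}

\begin{proof}
The functions $\omega$ have bounded derivatives. They are bounded above by (\ref{omega}), and bounded below because $\wca(g_i)$ is. Pass to a subsequence along which the $g_i$, together with $\omega$ and $f$, converge. The limit has $\Xi=0$ and $Z=0$, so it is of the form $\gamma+u$ and solves (\ref{EL}) and (\ref{red}).

Using graded orthonormal frames over a point of $\Bt$, we see that its bracket and holonomy $(\mu',\rho')$ are a limit of pairs $h_i.(\mu_0,\rho)$ with $h_i\in\prod\Gl(V_\lambda)$. The numbers $\chi(h_i)$ are bounded, since $\omega$ is. After multiplying by a convergent sequence $e^{s_i(D-I/2)}$, we may assume that $h_i\in H$. Then $(\mu',\rho')\in\overline{H.(\mu_0,\rho)}$, and the limit of $P$ is $P'\circ u$.

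Pair the second equation in (\ref{red}) with $\grad P'$ and integrate. Since $P'$ is convex,
$$
\int_B|\grad P'|^2\,dm=-2\int_B\tr_\gamma\Hess P'(du,du)\,dm\leq0.
$$
Thus $u$ takes values in the set of minima of $P'$, and $P'\circ u$ is constant. Subtracting the trace of the first equation in (\ref{red}) from (\ref{EL}), we find that $\Delta f-|\nabla f|^2-f$ is constant. Evaluating at a maximum and at a minimum shows that $f$ is constant. Therefore $u$ is harmonic and $\rho'$ is semisimple. It has the same character as $\rho_0$, so $\rho'\simeq\rho_0$, and $\gamma$ satisfies (\ref{HE}).

Since $P'$ has a minimum, $H.\mu'$ contains a minimal vector and is closed \cite{RS}. By Proposition \ref{closed} we may take $(\mu',\rho')=(\mu_\infty,\rho_\infty)$. Then $u$ is a harmonic map into $\pca_\infty$ and $P'\circ u=0$. If $\gamma=\gb$, the limit is $g_\infty$, and $\wca(g_i)\to\nu(\gb)$ by (\ref{nuval}).
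\end{proof}

\section{Convergence without symmetry}\label{conv}

For a tensor $h$ on $M$, lifted to $X$, let
$$
\overline h=\int_{\Lambda\backslash N}n^*h\,dn,
$$
where $dn$ is the invariant probability measure. This is an invariant tensor on $M$. With respect to an invariant metric $g$, averaging commutes with $\nabla$ and does not increase $C^l$ norms. Let $d(g)$ be the largest intrinsic diameter of a fibre $\Lambda\backslash N.x$.

\begin{lemma}\label{avg}
If $|T|\leq A$, then $\|h-\overline h\|_{C^1}\leq C\,d(g)\|h\|_{C^2}$, where $C$ depends only on $A$ and $\dim M$.
\end{lemma}

\begin{proof}
Fix $x\in X$. Each class in $\Lambda\backslash N$ is reached by a path $n(r)$ from the identity such that $n(r).x$ has length at most $d(g)$. We have $\frac{d}{dr}n(r)^*h=n(r)^*L_{U_r}h$, where $U_r\in\ngo$ is the Killing field which equals the velocity of $n(r).x$ at that point. Moreover
$$
|L_Uh|\leq|U||\nabla h|+C|\nabla U||h|\leq C|U|\,\|h\|_{C^1}.
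$$
Integrating gives $|h-\overline h|\leq Cd(g)\|h\|_{C^1}$. The same argument applies to $\nabla h$.
\end{proof}

We also use the standard estimates for the Ricci--DeTurck flow (see \cite{S}). Let $g(\tau)$, $0\leq\tau\leq\tau_0$, solve (\ref{nrf}) on a closed manifold, with $\|\Rm\|_{C^4}\leq A$. If $\eta=\|\hat g-g(0)\|_{C^1}$ is small enough, then the solution of (\ref{nrf}) starting at $\hat g$ exists on $[0,\tau_0]$. Up to diffeomorphisms it equals $g(\tau)+h(\tau)$, with
\begin{equation}\label{DT}
\|h(\tau)\|_{C^1}\leq C\eta,\qquad\|h(\tau_0)\|_{C^l}\leq C_l\,\eta\quad\mbox{for all }l.
\end{equation}
If all derivatives of the curvature of $g(0)$ are bounded, smallness of $h(0)$ in $C^l$ also persists on $[0,\tau_0]$. These estimates follow from the maximum principle. Their constants depend on the dimension, $\tau_0$ and the curvature bounds, but not on the injectivity radius.

\begin{proof}[Proof of Theorem \ref{main}]
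Let $\varepsilon$ be as in Definition \ref{stable}. Choose $A$ so that $\|\Rm\|_{C^4}$ and $|T|$ are at most $A-2$ for $g_\infty$. Call an invariant metric {\it admissible} if
\begin{equation}\label{adm}
\|\Rm\|_{C^4}\leq A,\quad |T|\leq A,\quad\dist(\gamma)\leq\tfrac{\varepsilon}{2},\quad(\Ric+\unm g)|_E\geq\tfrac{\lambda_1}{2}g|_E.
\end{equation}
By the doubling time and derivative estimates, there is $\tau_0>0$ with the following property. The solution $g(\tau)$ of (\ref{nrf}) starting at any admissible $g$ exists on $[0,\tau_0]$, with uniform bounds on $\|\Rm\|_{C^4}$ and $|T|$, with $\dist(\gamma)\leq\varepsilon$, and with $\Ric+\unm g\geq\frac{\lambda_1}{4}g$ on $E$. By (\ref{Wnu}) and stability,
\begin{equation}\label{step}
\wca(g(\tau))\leq\nu(\gb),\qquad d(g(\tau))\leq e^{-\lambda_1\tau/4}d(g).
\end{equation}

\smallskip
\noindent{\it Step 1.} We claim that there is $\delta>0$ such that, if $g$ is admissible and $\wca(g)\geq\nu(\gb)-\delta$, then $g(\tau_0)$ satisfies (\ref{adm}) with the better constants $A-1$, $\varepsilon/4$ and $3\lambda_1/4$.

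Otherwise there are counterexamples $g_i$ with $\delta_i\to0$. Proposition \ref{mono} and (\ref{step}) give $\int_0^{\tau_0}J(g_i(\tau))\,d\tau\to0$. On $[\tau_0/2,\tau_0]$ these flows have bounded geometry. Their base metrics have $\dist\leq\varepsilon$, and so are smoothly precompact modulo diffeomorphisms. On this interval $J$ is uniformly Lipschitz in $\tau$, since the linearization of (\ref{EL}) in $f$ is uniformly invertible. Hence $J(g_i(\tau_0))\to0$.

By Lemma \ref{limit}, any limit of the base metrics at time $\tau_0$ is harmonic-Einstein. By stability it is a pull-back of $\gb$. The same lemma then gives $g_i(\tau_0)\to g_\infty$ along a subsequence. But $g_\infty$ satisfies the improved inequalities strictly, a contradiction.

\smallskip
\noindent{\it Step 2.} Let $g$ be as in Step 1, and let $\hat g$ be any metric with $\eta=\|\hat g-g\|_{C^1(g)}$ small. With $h$ as in (\ref{DT}), put
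$$
\hat g'=g(\tau_0)+h(\tau_0),\qquad g'=g(\tau_0)+\overline{h(\tau_0)},\qquad\eta'=\|\hat g'-g'\|_{C^1(g')}.
$$
Thus $\hat g'$ is the evolution of $\hat g$ up to a diffeomorphism, and $g'$ is invariant. By Step 1 and (\ref{DT}), $g'$ is admissible when $\eta$ is below a uniform threshold. After lowering this threshold, there are uniform constants $C$ and $\sigma<1$ such that
\begin{equation}\label{iter}
\eta'\leq C\,d(g)\,\eta,\qquad d(g')\leq\sigma\,d(g),\qquad\wca(g')\geq\wca(g(\tau_0))-C\eta.
\end{equation}
The first inequality follows from Lemma \ref{avg}, and the second from (\ref{step}). The third follows from (\ref{dW}), since $Z$ is bounded on the segment from $g(\tau_0)$ to $g'$.

Lemma \ref{approx} provides an admissible metric $g_0$ with
\begin{equation}\label{start}
\wca(g_0)\geq\nu(\gb)-\delta/2,\qquad C\,d(g_0)\leq\unm.
\end{equation}
Consider the open set of metrics $\hat g_0$ for which $\eta_0=\|\hat g_0-g_0\|_{C^1}$ is below the threshold and $2C\eta_0<\delta/2$. Repeating the construction gives pairs $(\hat g_j,g_j)$. By induction, using (\ref{iter}) and Proposition \ref{mono}, each $g_j$ is admissible and
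$$
\eta_j\leq2^{-j}\eta_0,\qquad d(g_j)\leq\sigma^jd(g_0),\qquad\wca(g_j)\geq\wca(g_0)-C\sum_{i<j}\eta_i\geq\nu(\gb)-\delta.
$$
The construction therefore never stops, and the flow of $\hat g_0$ is immortal.

\smallskip
\noindent{\it Step 3.} For $j\geq1$, (\ref{DT}) shows that the $g_j$ have bounded geometry and that $\|\hat g_j-g_j\|_{C^l}\leq C_l\eta_{j-1}$. Hence, up to diffeomorphisms, the normalized flow of $\hat g_0$ at time $j\tau_0+\tau$ differs from $g_j(\tau)$ by a tensor which tends to zero in every $C^l$, uniformly in $\tau\in[0,\tau_0]$. The metrics $g_j(\tau)$ have bounded curvature and diameter, which proves (i).

Summing the last inequality in (\ref{iter}) gives
$$
c\sum_j\int_0^{\tau_0}J(g_j(\tau))\,d\tau\leq\nu(\gb)-\wca(g_0)+2C\eta_0.
$$
Thus $J(g_j(\tau))\to0$ uniformly in $\tau$. As in Step 1, every sequence $g_{j_i}(\tau_i)$ with $j_i\to\infty$ has a subsequence converging to $g_\infty$. This proves (iii). It also proves (ii), because $d(g_j(\tau))\to0$.
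\end{proof}

\section{Examples}\label{exa}

The following criterion rests on Koiso's Bochner formula \cite{Ko}.

\begin{proposition}\label{crit}
Let $\gb$ be a harmonic-Einstein metric of nonpositive sectional curvature whose harmonic map $u$ is totally geodesic. Then $\gb$ is stable in each of the following cases:
\begin{itemize}
\item[(i)] $\Theta=u^*g_\pca$ is positive definite;
\item[(ii)] $\dim B\geq3$ and $\gb$ has negative sectional curvature;
\item[(iii)] $\dim B\geq3$ and $(\Bt,\gb)$ is an irreducible symmetric space.
\end{itemize}
\end{proposition}

\begin{proof}
All derivatives refer to $\gb$, and $dm$ is its normalized volume. For a symmetric tensor $a$, let $a_j$ be its eigenvalues and let $K_{jl}$ be the sectional curvatures in an eigenbasis. Write $\langle\mathring Ra,a\rangle=\sum_{j\neq l}K_{jl}a_ja_l$. Integration by parts gives
\begin{align*}
Q(a):={}&\int_B\big(|\nabla a|^2-2\langle\mathring Ra,a\rangle+2\tr a^2\Theta\big)\,dm\\
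={}&\int_B\Big(\unm|d^\nabla a|^2+|\dv a|^2-\unm\sum_{j\neq l}K_{jl}(a_j+a_l)^2+2\tr a^2\Theta\Big)\,dm\geq0.
\end{align*}
In cases (i) and (ii), $Q(a)=0$ clearly forces $a=0$. In case (iii), suppose that $Q(a)=0$ and that $a$ has an eigenvalue $\alpha\ne0$ at some point. Identify the tangent space with the space $\mathfrak p$ of a Cartan decomposition. Eigenvectors commute unless their eigenvalues sum to zero. By irreducibility $\mathfrak p=\mathfrak p_\alpha\oplus\mathfrak p_{-\alpha}$, and both summands are abelian. Hence the dimension is at most twice the rank, which happens only for the hyperbolic plane. Thus in all cases $Q(a)\geq c\|a\|^2_{H^1}$, with $c>0$.

Let $\gamma$ be $C^3$-close to $\gb$. By the implicit function theorem, as in Ebin's slice theorem, we may pull it back so that $\dv(\gamma^{-1})=0$, keeping it $C^{2,\alpha}$-close. Write $\gamma=\gb(e^a\cdot,\cdot)$, so that $|\dv a|\leq C|a||\nabla a|$. In (\ref{nu}) choose $f=\log\vol(\gb)+\unm\tr a$, for which $e^{-f}d\vol_\gamma=dm$.

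Since $\nabla du=0$ and $\dv(\gamma^{-1})=0$, the map $u$ is critical for the convex functional $\int|du|^2_\gamma\,dm$, and so minimizes it. Therefore
$$
\nu(\gamma)\leq\fca(\gamma,f)-\int_B\big(f+\tr(e^{-a}\Theta)\big)\,dm.
$$
With $dm$ fixed, $\fca$ has gradient $-(\Ric+\Hess f)$. Differentiating once more shows that its quadratic term in $a$ is
$$
\int_B\big(-\unc|\nabla a|^2+\unm\langle\mathring Ra,a\rangle+\unm|\dv a|^2\big)\,dm.
$$
The linear terms in the bound for $\nu(\gamma)$ cancel by (\ref{HE}), and we obtain
$$
\nu(\gamma)\leq\nu(\gb)-\unc Q(a)+C\|a\|_{C^2}\|a\|^2_{H^1}\leq\nu(\gb).
$$

Now suppose that $\gamma$ is harmonic-Einstein. This time we pull it back so that the identity map $(B,\gamma)\to(B,\gb)$ is harmonic. The implicit function theorem allows this, since $\Ric(\gb)\leq0$ and so the kernel of the linearized problem consists of parallel fields, which generate isometries. The totally geodesic map $u$ is then $\gamma$-harmonic. Thus $\Ric(\gamma)+\unm\gamma=\Theta$, and the DeTurck field of $\gamma$ vanishes. In DeTurck's gauge this equation is elliptic, with linearization
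$$
a\longmapsto\unm(\nabla^*\nabla a-2\mathring Ra+\Theta a+a\Theta).
$$
Its quadratic form is $\unm Q$, so it is invertible. By the inverse function theorem, $\gamma=\gb$.
\end{proof}

\subsection{Solvmanifolds}

\begin{corollary}\label{solv}
Every closed infrasolvmanifold satisfies the conclusions of Theorem {\rm\ref{main}}, with $\gb$ flat. The limit is a solsoliton with Lie algebra $\ag\ltimes\ngo_\infty$, where $\ngo_\infty$ is a nilsoliton, $\ag$ is an abelian algebra of symmetric derivations, and $\langle Y,Y\rangle=2\tr Y^2$ on $\ag$. It depends only on the fundamental group.
\end{corollary}

\begin{proof}
By \cite{Ba}, the manifold is diffeomorphic to $\Gamma\backslash U$, where $U$ is the unipotent radical of the algebraic hull of $\Gamma$. Let $\Lambda$ be the Fitting subgroup of $\Gamma$, and let $N\subset U$ be its Zariski closure. This gives a nilpotent fibration with $\Bt=U/N=\RR^k$. The group $\Gb$ acts affinely, and a normal subgroup $\ZZ^k$ of finite index acts as a lattice of translations.

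For an invariant Euclidean metric on $\RR^k$, the harmonic map $u$ is totally geodesic by Bochner's formula. Hence $\Theta$ is a constant form. For $a\in\ZZ^k$ we have $\Theta(a,a)=\sum(\log|\alpha|)^2$, summed over the eigenvalues $\alpha$ of $\rho_0(a)$.

If $\Theta(a,a)=0$, then by Kronecker's theorem a power of $a$ acts unipotently on $\ngo$. A lift of this power generates with $\Lambda$ a nilpotent subnormal subgroup of $\Gamma$. Such a subgroup lies in the Fitting subgroup, so $a=0$. Since the characteristic polynomials are integral, $\Theta(a,a)$ takes only finitely many values below any bound. It is therefore bounded away from zero on $\ZZ^k\smallsetminus\{0\}$, and $\Theta$ is positive definite by Minkowski's theorem.

So $\gb=2\Theta$ is harmonic-Einstein, and it is stable by Proposition \ref{crit}. The map $u$ parametrizes a flat in $\pca_\infty$, which is the orbit of an abelian algebra $\ag$ of symmetric derivations. Thus (\ref{ginf}) is the construction of \cite[Section 4]{L2} with $c=-\unm$. All these data are determined by $\Gamma$.
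\end{proof}

\begin{corollary}\label{leftinv}
Let $M=\Gamma\backslash S$ be compact, where $S$ is simply connected and completely solvable. Every left-invariant metric has a neighbourhood, in the space of all metrics on $M$, on which the conclusions of Theorem {\rm\ref{main}} hold.
\end{corollary}

\begin{proof}
Take for $N$ the nilradical, which meets $\Gamma$ in a lattice by Mostow's theorem. Then $B$ is a torus. For any translation invariant metric on $B$ we have $\Theta(Y,Y)=\tr(\ad Y)^2$, which is positive definite on $\sg/\ngo$. Hence $\gb=2\Theta$ is stable.

For a left-invariant metric, $\gamma$ is flat, $f$ is constant, and
$$
\wca=-\log\vol(\gamma)-|\theta|^2-\unc|F|^2-P,\qquad|\theta|^2\geq\tr_\gamma\Theta.
$$
Along (\ref{nrf}) the entropy is nondecreasing. By this formula and (\ref{omega}), it is bounded above, $\gamma$ stays in a compact set, and $\theta$, $F$ and $\mu$ are bounded. Since $\tr(\ad Y)^2\geq0$, the skew-symmetric part of $\ad Y|_\ngo$ is bounded by its symmetric part. So the structure constants in orthonormal frames are bounded, and the flow is immortal with bounded geometry.

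It follows that $J\to0$. By Lemma \ref{limit}, every limit of $\gamma$ is harmonic-Einstein, and being flat it equals $2\Theta$. The same lemma gives $g(\tau)\to g_\infty$ and $\wca\to\nu(\gb)$. In particular the fibres eventually shrink exponentially. For large $\tau$, the metric $g(\tau)$ is therefore admissible and satisfies (\ref{start}). Continuous dependence on the initial metric over a finite time interval completes the proof.
\end{proof}

\begin{example}
The last example in \cite{L2} is a compact quotient of $S=\RR\ltimes\RR^4$. The generator of $\RR$ acts by the sum of a nilpotent Jordan block of size two and a nonzero traceless diagonal block, and $S$ admits no solsoliton. Here $\rho_\infty$ is obtained by replacing the Jordan block by zero. All left-invariant metrics on this closed $5$-manifold, and all metrics near them, flow to $\mathrm{Sol}\times\RR^2$.
\end{example}

\subsection{Bases with negative Ricci curvature}

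\begin{corollary}\label{rank}
Let $M$ have a nilpotent fibration such that $\Gb$ acts by isometries on an irreducible symmetric space $\Bt$ of noncompact type, which is not real or complex hyperbolic. Then the conclusions of Theorem {\rm\ref{main}} hold, and $g_\infty$ is a solsoliton.
\end{corollary}

\begin{proof}
By geometric superrigidity \cite{C2,MSY}, equivariant harmonic maps from $\Bt$ to $\pca$ are totally geodesic. Hence $\Theta$ is parallel, and $\gb=2(\Theta-\Ric)$ is a multiple of the symmetric metric which solves (\ref{HE}). It is stable by Proposition \ref{crit}.

The map $u:\Bt\to\pca_\infty$ is equivariant for a homomorphism from a cover of the transvection group of $\Bt$ to $H_{\mu_\infty}$. If $S_0$ is an Iwasawa subgroup, then $S_0\ltimes N_\infty$ acts simply transitively and isometrically on $X_\infty$. The operator $D$ is a derivation of its Lie algebra, so $g_\infty$ is a solsoliton.
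\end{proof}

\begin{corollary}\label{neg}
Let $M$ have a nilpotent fibration over a negatively curved Einstein manifold $(B,\gb)$ of dimension $\geq3$, scaled so that $\Ric=-\unm\gb$. If $\rho_0$ has finite image, then the conclusions of Theorem {\rm\ref{main}} hold, and $g_\infty$ is the product of $\Bt$ and a nilsoliton.
\end{corollary}

\begin{proof}
The harmonic map is constant, so Proposition \ref{crit}(ii) applies.
\end{proof}

\begin{example}
Let $M$ be a principal circle bundle with non-torsion Euler class over a closed hyperbolic $n$-manifold, $n\geq3$. Such a manifold has no locally homogeneous metric (see \cite{BK}). Nevertheless, by Corollary \ref{neg}, an open set of metrics on $M$ flows to the solsoliton $H^n\times\RR$.
\end{example}

\end{document}
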